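\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cantor}{\mathfrak{C}}

\title[Commutators in Thompson groups]{The Elements of Thompson Groups that are Commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The commutator width of a perfect group is the least $n$ such that every element is a product of $n$ commutators.
It is known to be finite for the simple Thompson groups $[F,F]$, $T$ and $V$.
We determine which of their elements are commutators: all those of $[F,F]$ and of $V$, and all those of $T$ except the involutions.
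The result for $V$ follows from a theorem on products of two conjugacy classes, which gives the analogues of the conjectures of Ore and of J.~G.~Thompson for a large family of simple groups acting on the Cantor set.
\end{abstract}

\maketitle

\section{Introduction}

A group $G$ has the \textbf{Ore property} if each of its elements is a commutator $[x,y]=xyx^{-1}y^{-1}$ with $x,y\in G$.
Writing $h^G$ for the conjugacy class of $h$, this says that $G$ is covered by the products $h^G(h^{-1})^G$.
More generally, the \textbf{commutator width} of a perfect group is the least $n$, possibly infinite, such that every element is a product of $n$ commutators.

The property goes back to \cite{Ore}, where Ore conjectured it for non-abelian finite simple groups.
His conjecture was proved in \cite{LOST}.
A stronger conjecture, due to J.~G.~Thompson, states that each of these groups is the square of a conjugacy class.
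Infinite simple groups are more varied.
The identity component of the homeomorphism group of a sphere has the Ore property (\cite{Tsuboi}), while there are finitely generated (\cite{Muranov}) and even finitely presented (\cite{CF}) simple groups of infinite commutator width.

Among the best known infinite simple groups are R.~Thompson's groups $T$ and $V$ and the commutator subgroup of his group $F$ (see \cite{CFP}).
An argument of Dennis and Vaserstein (\cite{DV}, see also \cite{BIP}) shows that $[F,F]$ has commutator width at most two.
Gal and Gismatullin obtained in \cite{GG} the bound three for a family of groups acting on the Cantor set that includes $V$, and bounds for $T$ can be found in \cite{GL}.
These results leave open whether one commutator is enough, and to our knowledge this had not been decided for any of the three groups.

We settle the question for all three, and the answer is not the same in every case.

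\begin{maintheorem}\label{THM main}
The groups $[F,F]$ and $V$ have the Ore property.
An element of $T$ is a commutator if and only if its order is not $2$, and the commutator width of $T$ is exactly two.
\end{maintheorem}

Our starting point is an idea from the study of invariable generation, due to Gelander, Golan and Juschenko (\cite{GGJ}) and developed for rearrangement groups by Perego and Tarocchi (\cite{PT}).
Following \cite{PT}, call an action \textbf{CO-transitive} if every proper compact set can be moved into every non-empty open set.
If an element of a CO-transitive group has a wandering open set, then its conjugacy class contains elements whose wandering sets fill nearly the whole space (\cite[Corollary 5.1]{PT}).
In those papers this is used to play ping-pong.
Here it is used to choose representatives of two conjugacy classes whose product agrees with a given element outside a small wandering set.
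The new step is to remove the remaining error without leaving the two classes (Proposition~\ref{PROP absorption}).

On the Cantor set the method gives much more than the Ore property.
A group of homeomorphisms is \textbf{full} if it contains every homeomorphism that locally agrees with its elements.

\begin{theorem}\label{THM cantor}
Let $\Gamma$ be a full CO-transitive group of homeomorphisms of the Cantor set and let $G=[\Gamma,\Gamma]$.
If each of $h_1,h_2\in G$ has an orbit with at least $14$ points, then $h_1^Gh_2^G$ contains every non-trivial element of $G$.
\end{theorem}

The hypothesis holds for all elements of infinite order.
For a word $w$, let $w(G)$ be the set of its values in $G$.

\begin{corollary}\label{COR examples}
Every group $G$ as in Theorem~\ref{THM cantor} has the Ore property, is the square of one of its conjugacy classes, and equals $w_1(G)w_2(G)$ for any two non-trivial words $w_1,w_2$.
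This applies to:
\begin{itemize}
\item Thompson group $V$ and the commutator subgroups of the Higman-Thompson groups $V_{r,n}$;
\item the Brin-Thompson groups $nV$ (\cite{Brin});
\item the Neretin groups (\cite{Kapoudjian});
\item the commutator subgroups of R\"over-Nekrashevych groups (\cite{Nek});
\item the commutator subgroups of topological full groups of infinite irreducible one-sided shifts of finite type (\cite{Matui}).
\end{itemize}
\end{corollary}

The statement about words is the analogue of the theorem of \cite{LST} on large finite simple groups.
For parallels with finite simple groups that concern generation, see \cite{BDHH}.

Three further debts should be recorded.
Obtaining a commutator by multiplying with a strongly contracting map is the strategy of \cite{Tsuboi}, where the resulting maps are conjugate for topological reasons that are not available in Thompson groups.
The two-commutator argument of \cite{DV,BIP} is one of our ingredients.
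Finally, the obstruction for involutions in $T$ rests on a fact about Euler numbers that follows from work of Ghys and Sergiescu (\cite{Ghys87,GS}).

\section{Thompson Groups and Full Groups}

This Section fixes the notation and collects the standard facts that we need.
Groups act on the left.
A permutation is \textbf{supported in} a set $S$ if it is the identity outside $S$, and $G_S$ is the subgroup of the elements of $G$ that are supported in $S$.
We will often use that a product $h_1^Gh_2^G$ is invariant under conjugation, and that the elements of $h^G(h^{-1})^G$ are commutators:
\[ xhx^{-1}\cdot yh^{-1}y^{-1}=[xhx^{-1},yx^{-1}]. \]

\subsection{The interval and the circle}

A \textbf{dyadic interval} is any non-degenerate compact interval whose endpoints are dyadic rationals.
A \textbf{dyadic map} is an increasing piecewise linear homeomorphism between dyadic intervals, with finitely many breakpoints, all of them dyadic, and with slopes that are powers of $2$.
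For sets of real numbers, $K<L$ means that each point of $K$ is smaller than each point of $L$.

The group $F$ consists of the dyadic maps of $[0,1]$ onto itself.
Let $\widetilde T$ be the group of homeomorphisms of $\mathbb R$ that commute with $x\mapsto x+1$ and restrict to a dyadic map on $[0,1]$.
The group that it induces on $S^1=\mathbb R/\mathbb Z$ is $T$.

For a dyadic interval $K$, let $F_c(K)$ be the group of dyadic maps $K\to K$ that are the identity near both endpoints.
Extending by the identity, we view it inside $[F,F]$ when $K\subseteq[0,1]$, and inside $T$ when $K$ has length less than $1$.
By \cite[Section 4]{CFP}, there is a dyadic map between any two dyadic intervals, and $[F,F]=F_c([0,1])$ is simple.
Hence every $F_c(K)$ is isomorphic to $[F,F]$ and is perfect.
Filling gaps with arbitrary dyadic maps gives the following.

\begin{lemma}\label{LEM interpolation}
Let $K_1<\dots<K_n$ and $L_1<\dots<L_n$, and let each $f_i\colon K_i\to L_i$ be a dyadic map or a map between two single dyadic points.
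\begin{enumerate}
\item If all these sets lie in $(0,1)$, then some element of $[F,F]$ extends every $f_i$.
\item If $K_n<K_1+1$ and $L_n<L_1+1$, then some element of $\widetilde T$ extends every $f_i$.
\end{enumerate}
\end{lemma}

\subsection{The Cantor set}\label{SUBSEC cantor}

Let $\Gamma$ be a full CO-transitive group of homeomorphisms of the Cantor set $\Cantor$.
The basic example is $V$, the group of homeomorphisms of $\{0,1\}^{\mathbb N}$ that are locally prefix replacements; it is simple, so $[V,V]=V$.

A \textbf{$\Gamma$-map} is an injective map from a clopen subset of $\Cantor$ to $\Cantor$ that locally agrees with elements of $\Gamma$.
If the domain and the image of a $\Gamma$-map $\phi$ are disjoint, then $\Gamma$ contains its \textbf{swap}, which is $\phi$ on the domain, $\phi^{-1}$ on the image and the identity elsewhere.
In the same way, if $\gamma_1C,\dots,\gamma_nC$ are disjoint translates of a non-empty clopen set, then permuting them by means of the maps $\gamma_j\gamma_i^{-1}$ embeds $\operatorname{Sym}(n)$ in $\Gamma$.
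By CO-transitivity such translates exist for all $n$, so $[\Gamma,\Gamma]$ contains every alternating group.

\section{CO-Transitivity}\label{SEC transitivity}

Let $\Gamma$ be as in Subsection~\ref{SUBSEC cantor} and let $G=[\Gamma,\Gamma]$.
We show that a conjugacy class of $G$ with a long orbit contains elements whose behavior is prescribed on nearly all of $\Cantor$.

\begin{lemma}\label{LEM extension}
A $\Gamma$-map $\phi\colon K\to\Cantor$ with $K\neq\Cantor$ and $\phi K\neq\Cantor$ extends to an element of $G$.
\end{lemma}

\begin{proof}
We first check that $\Gamma=G\,\Gamma_E$ for every non-empty clopen set $E$.
Given $1\neq\gamma\in\Gamma$, choose a non-empty clopen set $C$ with $C\cap\gamma C=\emptyset$ and $C\cup\gamma C\neq\Cantor$, and let $\sigma$ be the swap of $\gamma|_C$.
Both factors of $\gamma=\sigma\cdot\sigma\gamma$ are supported in proper clopen sets, so both have conjugates in $\Gamma_E$.
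Conjugate elements are congruent modulo $G$, and the claim follows.

Now choose $\gamma\in\Gamma$ with $\gamma K\cap\phi K=\emptyset$, and let $\sigma$ be the swap of $\phi\gamma^{-1}\colon\gamma K\to\phi K$.
Then $\sigma\gamma$ extends $\phi$.
Write $\sigma\gamma=kt$ with $k\in G$ and $t$ supported in $\Cantor\setminus K$.
The element $k$ also extends $\phi$.
\end{proof}

\begin{lemma}\label{LEM prescribe}
Let $\phi\colon K\to\Cantor$ be a $\Gamma$-map such that $K\cup\phi K\neq\Cantor$ and the iterate $\phi^n$ is nowhere defined.
If $h\in G$ has an orbit with at least $n$ points, then some element of $h^G$ extends $\phi$.
\end{lemma}

\begin{proof}
There is a non-empty clopen set $W$ such that $W,hW,\dots,h^{n-1}W$ are disjoint and do not cover $\Cantor$.
Put $K_0=K\setminus\phi K$ and choose $\gamma\in\Gamma$ with $\gamma K_0\subseteq W$.
Each point of $K\cup\phi K$ can be written in exactly one way as $\phi^i(x)$ with $x\in K_0$ and $0\leq i<n$.
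The rule $\phi^i(x)\mapsto h^i\gamma(x)$ therefore defines a $\Gamma$-map, whose domain and image are proper.
By Lemma~\ref{LEM extension} it extends to some $k\in G$.
On $K$ we have $k\phi=hk$, so $k^{-1}hk$ extends $\phi$.
\end{proof}

\begin{remark}\label{RMK compress}
On the interval and on the circle we will enlarge the set of agreement in a more direct way.
If $h$ agrees with $e$ outside a set $K$, then its conjugate $e^{-n}he^n$ agrees with $e$ outside $e^{-n}K$.
It thus suffices to build $e$ so that $e^{-n}$ compresses $K$ into a chosen small interval.
\end{remark}

\section{Wandering Sets}

We use a finite version of the wandering sets of \cite{GGJ,PT}.
Unless stated otherwise, in this Section $G$ is any group of permutations of a set.

\begin{definition}
A set $S$ is \textbf{$n$-wandering} for $f\in G$ if $f^iS\cap S=\emptyset$ for $0<i\leq n$.
Equivalently, any $n+1$ consecutive sets of the sequence $(f^iS)_{i\in\mathbb Z}$ are pairwise disjoint.
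\end{definition}

The goal of the Section is the next Proposition.
It says that, when $b$ and $e$ push a wandering set along the same route, errors supported on that route can be absorbed by conjugating $b$ and $e$.

\begin{proposition}\label{PROP absorption}
Let $b,e\in G$, let $m,r\geq1$ and let $S$ be a set such that:
\begin{enumerate}
\item $b^{ri}$ and $e^i$ agree on $S$ for $0\leq i\leq2m$;
\item $S$ is $r(2m+1)$-wandering for $b$ and $(2m+1)$-wandering for $e$.
\end{enumerate}
Let $y,y'\in G_S$ be such that $y'y$ is a product of $m$ commutators of elements of $G_S$.
Choose $j\in\{-1,2m+1\}$ and put
\[ z=b^{rj}\,y\,b^{-rj},\qquad z'=e^{2m+1}\,y'\,e^{-(2m+1)}. \]
Then $bz'ez\in b^Ge^G$.
\end{proposition}

It will follow from Lemmas~\ref{LEM tower} and~\ref{LEM reversal}, one in each of the two Subsections below.

\subsection{Towers}

\begin{lemma}\label{LEM tower}
Let $S$ be $(q-p)$-wandering for $f$, and let $x_p,\dots,x_q\in G_S$ satisfy $x_qx_{q-1}\cdots x_p=1$.
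Then the element $u=\prod_{i=p}^qf^ix_if^{-i}$ equals $[k,f]$ for some $k\in\langle G_S,f\rangle$.
In particular $uf\in f^G$.
\end{lemma}

\begin{proof}
Put $y_i=x_i\cdots x_p$, so that $y_{p-1}=y_q=1$, and let $k=\prod_{i=p}^qf^iy_if^{-i}$.
Then $fkf^{-1}=\prod_{i=p}^qf^iy_{i-1}f^{-i}$.
Factors with distinct indices have disjoint supports and $y_iy_{i-1}^{-1}=x_i$, so $k(fkf^{-1})^{-1}=u$.
\end{proof}

We call $x_i$ the \textbf{entry} of $u$ at \textbf{level} $i$.
As a first application we recover the bound of \cite{DV,BIP}, in the local form that we need.

\begin{lemma}\label{LEM two}
\begin{enumerate}
\item[]
\item Each element of $F_c(K)$ is a product of two commutators of elements of $F_c(K)$.
\item Let $G=[\Gamma,\Gamma]$ be as in Section~\ref{SEC transitivity} and let $N\subsetneq U$ be non-empty clopen sets.
Each element of $G_N$ is a product of two commutators of elements of $G_U$.
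\end{enumerate}
\end{lemma}

\begin{proof}
In a permutation group $H$, suppose that $z=c_n\cdots c_1$, where the $c_i$ are commutators of elements of $H_S$, and that $S$ is $n$-wandering for some $t\in H$.
The element $v=\prod_{i=1}^nt^ic_it^{-i}$ is a single commutator, because the groups $t^iH_St^{-i}$ commute with each other.
By Lemma~\ref{LEM tower}, with entry $z^{-1}$ at level $0$, the element $u=z^{-1}v$ is a commutator too.
So $z=vu^{-1}$ is a product of two commutators in $H$.

For (1), write $z$ as a product of commutators in the perfect group $H=F_c(K)$.
All the elements involved are supported in a compact interval $S$ interior to $K$, and we can take any $t\in H$ with $S<tS$.

For (2), let $z\in G_N$ and choose clopen sets $N\subsetneq U_0\subsetneq U_1\subsetneq U$.
Let $\theta\colon\Cantor\to U_0$ be a $\Gamma$-map that is the identity on $N$ and sends $\Cantor\setminus N$ into $U_0\setminus N$.
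Sending $x$ to $\theta x\theta^{-1}$, extended by the identity, is a homomorphism $\Gamma\to\Gamma_{U_0}$ that fixes $z$.
Thus $z$ is a product of some number $n$ of commutators of elements of $\Gamma_{U_0}$.
Take $t\in\Gamma_{U_1}$ that cyclically permutes $U_0$ and $n$ disjoint translates of it inside $U_1\setminus U_0$.
By the first paragraph, $z$ is a product of two commutators of elements of $\Gamma_{U_1}$.
Finally, let $\gamma,\gamma'\in\Gamma$ send $U_1$ to disjoint subsets of $U\setminus U_1$.
For $x,x'\in\Gamma_{U_1}$ we have $[x,x']=[[x,\gamma],[x',\gamma']]$, and both $[x,\gamma]$ and $[x',\gamma']$ lie in $G_U$.
\end{proof}

\subsection{Reversed Products}

The following identity is a form of the classical fact that gluing opposite sides of a $4m$-gon produces a surface of genus $m$.

\begin{lemma}\label{LEM reversal}
Let $\alpha,\beta$ be elements of a group $H$ such that $\beta\alpha^{-1}$ is a product of $m$ commutators in $H$.
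Then there are $x_0,\dots,x_{2m}\in H$ with
\[ x_0x_1\cdots x_{2m}=\alpha\qquad\text{and}\qquad x_{2m}\cdots x_1x_0=\beta. \]
\end{lemma}

\begin{proof}
For $m=0$ take $x_0=\alpha=\beta$.
Otherwise write $\beta\alpha^{-1}=d[u,v]$, where $d$ is a product of $m-1$ commutators, and put
\[ x=\alpha^{-1}v,\qquad y=u\alpha,\qquad\alpha'=\alpha y^{-1}x^{-1},\qquad\beta'=x^{-1}y^{-1}\beta. \]
Then $yx\alpha'=[u,v]\alpha$ and $yx\beta'=\beta$, so $\beta'\alpha'^{-1}$ is conjugate to $d$.
By induction we find $x_0,\dots,x_{2m-2}$ for the pair $\alpha',\beta'$, and we set $x_{2m-1}=x$ and $x_{2m}=y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP absorption}]
By Lemma~\ref{LEM reversal} there are $x_0,\dots,x_{2m}\in G_S$ such that $x_0\cdots x_{2m}=y'$ and $x_{2m}\cdots x_0=y^{-1}$.
Hypothesis (1) allows us to define
\[ s=\prod_{i=0}^{2m}e^ix_ie^{-i}=\prod_{i=0}^{2m}b^{ri}x_ib^{-ri}. \]
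The element $bz'ez$ is conjugate to $zbz'e=(zbs)(s^{-1}z'e)$, and we apply Lemma~\ref{LEM tower} to each factor.

With respect to $e$, the element $s^{-1}z'$ has entries $x_0^{-1},\dots,x_{2m}^{-1},y'$ at the levels $0,\dots,2m+1$.
Since $y'x_{2m}^{-1}\cdots x_0^{-1}=1$, we get $s^{-1}z'e\in e^G$.

With respect to $b$, the element $sz$ has entry $x_i$ at level $ri$, entry $y$ at level $rj$ and trivial entries in between.
The product of these entries from the top down is $yx_{2m}\cdots x_0$ or $x_{2m}\cdots x_0y$, according to the value of $j$, and it is trivial in both cases.
So $szb\in b^G$, and hence $zbs\in b^G$.
\end{proof}

\section{Proof of the Theorem}

We treat the Cantor set, the interval and the circle in this order, and we finish with the involutions of $T$.
The Main Theorem is the combination of Corollary~\ref{COR examples}, Theorem~\ref{THM interval} and Corollary~\ref{COR T}.

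\subsection{The Cantor Set}

\begin{proof}[Proof of Theorem~\ref{THM cantor}]
Let $1\neq g\in G$.
As $g$ moves infinitely many points, there are non-empty clopen sets $C_0,\dots,C_7$ such that $C_i\cap gC_i=\emptyset$ and the eight sets $g^{-1}C_i\cup C_i\cup gC_i$ are pairwise disjoint.
(The sets $g^{-1}C_i$ and $gC_i$ may meet.)
After shrinking $C_1,\dots,C_6$, we can assume that $C_i=\gamma_iC_0$ for $0\leq i\leq6$, with $\gamma_i\in\Gamma$.
Put $P=C_7$ and fix a non-empty clopen set $N\subsetneq C_6$.

Define a map $\phi$ on $\Cantor\setminus N$ as follows, using CO-transitivity for the last three items:
\begin{itemize}
\item for $0\leq i\leq4$, it sends $C_i$ onto $C_{i+1}$ by $\gamma_{i+1}\gamma_i^{-1}$;
\item for $0\leq i\leq4$, it sends $g^{-1}C_{i+2}$ onto $gC_i$ by $g\gamma_i\gamma_{i+2}^{-1}g$;
\item it sends $P$ onto a proper subset of $N$;
\item it sends $g^{-1}P$ onto a proper subset of $gN$;
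\item it sends the remaining part $R$ of $\Cantor\setminus N$ into $P$.
\end{itemize}
The listed domains are pairwise disjoint and so are the images, so $\phi$ is a $\Gamma$-map.
So is $\psi=g^{-1}\phi$.
Neither of the two has all of $N$ in its image.

The fourteen sets
\[ P,\ g^{-1}C_6,\ C_4,\ g^{-1}C_5,\ C_3,\ g^{-1}C_4,\ C_2,\ g^{-1}C_3,\ C_1,\ g^{-1}C_2,\ C_0,\ R,\ g^{-1}P,\ N \]
partition $\Cantor$, and $\psi$ sends each of the first thirteen into the next one (note that $g^{-1}C_1\subseteq R$).
Hence $\psi^{14}$ is nowhere defined.
Under $\phi$, a point of $R$ reaches $N$ in two steps, and a point of $C_0\cup\dots\cup C_4$ reaches $C_5\subseteq R$ in at most five.
A point of $gC_i$ with $i\leq6$ either lies in $R$, or lies in $g^{-1}C_i$ with $i\geq2$ and is sent to $gC_{i-2}$.
So the points of $g^{-1}P$ and of the sets $g^{-1}C_{i+2}$ reach $R$ in at most four steps.
It follows that $\phi^8$ is nowhere defined.

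By Lemma~\ref{LEM prescribe}, there are $e\in h_2^G$ extending $\phi$ and $d\in(h_1^{-1})^G$ extending $\psi$.
Let $b=gd^{-1}g^{-1}\in h_1^G$.
For $x\notin N$ we have $b(\phi(x))=gd^{-1}(\psi(x))=g(x)$.
Therefore $g=bez$ with $z\in G_N$.

The same formula shows that, for $0\leq i\leq4$, the element $b$ sends $C_{i+1}$ onto $gC_i$ by $g\gamma_i\gamma_{i+1}^{-1}$, and sends $gC_i$ onto $C_{i+2}$ by $\gamma_{i+2}\gamma_i^{-1}g^{-1}$.
Put $S=C_1$.
Then $b^{2i}$ and $e^i$ both restrict to $\gamma_{i+1}\gamma_1^{-1}$ on $S$ for $0\leq i\leq4$.
The set $S$ is $10$-wandering for $b$, with $b^{10}S=C_6$, and it is $5$-wandering for $e$, since $e^5S\subseteq P$.
The element $y=b^{-10}zb^{10}$ is supported in a proper clopen subset of $S$, so by Lemma~\ref{LEM two} it is a product of two commutators of elements of $G_S$.
Proposition~\ref{PROP absorption}, with $m=r=2$, $j=5$ and $y'=1$, gives $g\in b^Ge^G=h_1^Gh_2^G$.
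\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR examples}]
Embed $\operatorname{Alt}(17)$ in $G$ as in Subsection~\ref{SUBSEC cantor} and let $h$ be a $15$-cycle.
It is conjugate to its inverse in $\operatorname{Alt}(17)$, so $1\in h^Gh^G$.
By Theorem~\ref{THM cantor} we get $G=h^Gh^G=h^G(h^{-1})^G$, which proves the first two claims.

Free groups are residually finite and $G$ contains every finite group.
So each $w_i$ has a value $h_i\in G$ with $h_i^{13!}\neq1$, and such an element has an orbit with at least $14$ points.
Since $w_i(G)$ contains $1$ and $h_i^G$, the third claim follows.

The listed groups are commutator subgroups of groups whose defining actions on the Cantor set are full and CO-transitive; $V$, $nV$ and the Neretin groups are simple, so they equal their commutator subgroups.
\end{proof}

\subsection{The Interval}

\begin{theorem}\label{THM interval}
Every element of $G=[F,F]$ is a commutator of two elements of $G$.
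\end{theorem}

\begin{proof}
Let $1\neq g\in G$.
Inverses of commutators are commutators, so we can assume that $g$ moves some point to the right.
Choose dyadic intervals $A<C<gA$ and write $A_i=g^iA$ and $C_i=g^iC$.
Choose dyadic numbers $0<p<q<1$ with $g\in F_c([p,q])$.
The intervals $A_i$ and $C_i$ contain no fixed points of $g$, so they lie in $(p,q)$.

By Lemma~\ref{LEM interpolation} there is an $e\in G$ that sends each set in the first row of the table onto the set below it:
\[
\begin{array}{c|c|c|c|c|c|c}
A_0&C_0&A_1&C_1&A_2&C_2&\min A_3\\ \hline
{[p,\min C_0]}&A_1&C_1&A_2&C_2&A_3&q
\end{array}
\]
The maps on $A_0$ and $C_0$ are arbitrary dyadic maps.
Those on $A_1$, $C_1$, $A_2$ and $C_2$ are defined one after the other by the rule $e=ge^{-1}$.
Thus $b=ge^{-1}$ agrees with $e$ on these four intervals.

From the table, $e^7(\max A_0)=q$.
Also $e(\min A_0)=p<\min A_0$, so $e^7(\min A_0)<p$.
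Hence $z=e^{-7}ge^7$ belongs to $F_c(A_0)$.
As in Remark~\ref{RMK compress}, consider
\[ e_*=e^{-7}b^{-1}e^7=ez^{-1}. \]
This conjugate of $b^{-1}$ agrees with $e$ outside $A_0$, and $g=be_*z$.

Put $S=A_1$.
Then $b^i$ and $e_*^i$ agree on $S$ for $0\leq i\leq4$.
Both maps are increasing and send $S$ to $C_1>S$, so $S$ is $5$-wandering for both.
Since $A_0\subseteq eA_0$, we have $bA_0\subseteq beA_0=A_1$, so $y=bzb^{-1}$ lies in $F_c(S)$.
By Lemma~\ref{LEM two} it is a product of two commutators in that group.
Proposition~\ref{PROP absorption}, with $m=2$, $r=1$, $j=-1$ and $y'=1$, gives $g\in b^Ge_*^G=b^G(b^{-1})^G$.
\end{proof}

\subsection{The Circle}

An orbit of an element of $T$ may go around the circle quickly, leaving no room for the five levels that we have just used.
Theorem~\ref{THM interval} allows us to work with three.

A \textbf{trapping arc} for $h\in T$ is a proper closed arc that $h$ maps into its interior.
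If there is one, then there is one with dyadic endpoints, and the closure of its complement is a trapping arc for $h^{-1}$.

\begin{theorem}\label{THM circle}
If $h_1,h_2\in T$ have trapping arcs, then $h_1^Th_2^T$ contains every $g\in T$ with $g^2\neq1$.
\end{theorem}

\begin{proof}
Choose $x$ with $g^2(x)\neq x$, so that $x,g(x),g^2(x)$ are distinct.
Replacing $(g,h_1,h_2)$ by $(g^{-1},h_2^{-1},h_1^{-1})$ and $x$ by $g^2(x)$ if necessary, we can assume that this triple is positively ordered.
Then there are a lift of $g$ to $\widetilde T$, still denoted by $g$, and a dyadic interval $J$ such that
\[ J<gJ<g^2J<J+1. \]
Choose dyadic intervals $P<Q<A<B<C<D$ inside $J$, and write $A_i=g^iA$, and likewise for $B$, $C$ and $D$.
After conjugating $h_1$ and $h_2$ and lifting them to $\widetilde T$, we can assume that $h_1^{-1}$ maps $P$ into its interior and that $h_2$ maps $Q$ into its interior.

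By Lemma~\ref{LEM interpolation} there is an $e\in\widetilde T$ that acts according to the following table, which is split in two parts:
\[
\begin{array}{c|c|c|c|c}
g^{-1}P&g^{-1}(\min Q)&\min P&Q&A_0\\ \hline
h_1^{-1}P&\max P&\min Q&h_2Q&[\max Q,\min B_0]
\end{array}
\]
\[
\begin{array}{c|c|c|c|c|c|c}
B_0&C_0&D_0&A_1&B_1&C_1&D_1\\ \hline
D_0&A_1&B_1&C_1&D_1&A_2&E
\end{array}
\qquad\text{where }E=[\max C_2,\min P+1].
\]
Indeed, the twelve sources are in increasing order, so are the twelve targets, and we have $D_1<g^{-1}P+1$ and $E<h_1^{-1}P+1$.
We take $e=h_1^{-1}g$ on $g^{-1}P$ and $e=h_2$ on $Q$.
On $A_0$, $B_0$, $C_0$ and $D_1$ we use arbitrary dyadic maps, and on $D_0$, $A_1$, $B_1$ and $C_1$ we define $e$ successively by the rule $e=ge^{-1}$.
Put $b=ge^{-1}$ and $c=b^{-1}=eg^{-1}$.
Then $b$ agrees with $e$ on these last four intervals, and $c$ agrees with $h_1^{-1}$ on $P$.

We follow the endpoints of $A_0$ under $e$.
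The left one is sent to $\max Q$, and from then on it stays in the interior of $Q$.
For the right one we have
\[ \max A_0\mapsto\min B_0\mapsto\min D_0\mapsto\min B_1\mapsto\min D_1\mapsto\max C_2. \]
As $\max C_2>\max D_1$, the next two iterates are greater than $\min P+1$ and $\min Q+1$, respectively.
Hence
\begin{equation}\label{EQ e}
[\max Q,\min Q+1]\ \text{ lies in the interior of }\ e^7A_0.
\end{equation}
Next we follow the endpoints of $E$ under $c$.
The right one enters the interior of $P+1$ and stays there.
For the left one we have
\[ \max C_2\mapsto\max A_2\mapsto\max C_1\mapsto\max A_1\mapsto\min B_0. \]
As $g^{-1}(\min B_0)<\min P$, the next two iterates are smaller than $\min Q$ and $\max P$, respectively.
Hence
\begin{equation}\label{EQ c}
[\max P,\min P+1]\ \text{ lies in the interior of }\ c^6E.
\end{equation}

We now project everything to the circle, keeping the same names.
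Let
\[ e_*=e^{-7}h_2e^7\in h_2^T,\qquad b_*=c^{-7}h_1c^7\in h_1^T, \]
\[ z=e_*^{-1}e=e^{-7}(h_2^{-1}e)e^7,\qquad z'=b_*^{-1}b=c^{-6}(h_1c)^{-1}c^6, \]
so that $g=be=b_*z'e_*z$.
The element $h_2^{-1}e$ is the identity on $Q$, and $h_1c$ is the identity on $P$.
By \eqref{EQ e} and \eqref{EQ c} we get $z\in F_c(A_0)$ and $z'\in F_c(E)$.
In particular $e_*$ agrees with $e$ outside $A_0$, and $b_*$ agrees with $b$ outside $E$.

Put $S=D_0\cup A_1$.
The sets $S$, $eS=B_1\cup C_1$ and $e^2S=D_1\cup A_2$ are pairwise disjoint and avoid $A_0\cup E$, so $b_*^i$ and $e_*^i$ both agree with $e^i$ on $S$ for $0\leq i\leq2$.
Moreover $b_*^3S=B_2\cup C_2$ and $e_*^3S\subseteq[\max C_2,\min Q+1]$.
Thus $S$ is $3$-wandering for $b_*$ and for $e_*$.

Since $b_*A_0=bA_0\subseteq beA_0=A_1$, the element $y=b_*zb_*^{-1}$ lies in $F_c(A_1)$.
Since $e_*^3D_0=E$, the element $y'=e_*^{-3}z'e_*^3$ lies in $F_c(D_0)$.
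By Theorem~\ref{THM interval}, the product $y'y$ is a single commutator in $F_c(D_0)\times F_c(A_1)\leq T_S$.
Proposition~\ref{PROP absorption}, with $m=r=1$ and $j=-1$, gives $g\in b_*^Te_*^T=h_1^Th_2^T$.
\end{proof}

\subsection{Involutions of the Circle}

It remains to show that the exception in Theorem~\ref{THM circle} is a real one.
We use the following classical facts, for which \cite{Ghys01} is a general reference.
The Euler class of an orientation-preserving action on $S^1$ is the class of the central extension by $\mathbb Z$ obtained by taking lifts to $\mathbb R$.
The commutator of two lifts has translation number in $[-1,1]$.
If $\Lambda$ is the fundamental group of a closed oriented surface of genus $n\geq2$, then an action of $\Lambda$ is called \textbf{maximal} if its Euler number is $\pm(2n-2)$.
The actions of $\Lambda$ as a cocompact Fuchsian group are maximal.
Conversely, by Matsumoto's theorem (\cite{Matsumoto}), for each maximal action $\rho$ there are such a Fuchsian action $\rho_0$ and a continuous monotone map $\phi\colon S^1\to S^1$ of degree one with $\phi\circ\rho(\lambda)=\rho_0(\lambda)\circ\phi$ for all $\lambda\in\Lambda$.

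The next Lemma is not new, as it follows from \cite{Ghys87} together with \cite{GS}.
We include a direct proof, which uses almost invariant sets of the kind introduced in \cite{Farley}.

\begin{lemma}\label{LEM maximal}
No homomorphism $\rho\colon\Lambda\to T$ is maximal.
\end{lemma}

\begin{proof}
Suppose that $\rho$ is maximal, and let $\rho_0$ and $\phi$ be as above.
A \textit{standard arc} is an arc $[k/2^l,(k+1)/2^l]$ with $l\geq1$.
Say that $f\in T$ \textit{carries} a standard arc if it maps it affinely onto a standard arc.
Each $f\in T$ carries all but finitely many standard arcs.

Take $1\neq\gamma\in\Lambda$, let $\xi$ be the attracting point of $\rho_0(\gamma)$, and let $p$ be the left endpoint of the arc or point $\phi^{-1}(\xi)$.
Then $\rho(\gamma)$ fixes $p$ and is affine on a short arc $U=(p-\varepsilon,p)$.
The set $\phi(U)$ lies strictly to the left of $\xi$ and accumulates at $\xi$.
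So $\phi$ is not constant on $U$ and, as $\xi$ is attracting, the slope of $\rho(\gamma)$ on $U$ is less than $1$.
Choose a standard arc $K\subseteq U$ on which $\phi$ is not constant, so short that $\rho(\gamma)$ carries every standard arc that is no longer than $K$.
The set
\[ \Omega=\{\lambda\in\Lambda\mid\rho(\lambda)\text{ carries }K\} \]
contains all positive powers of $\gamma$, so it is infinite.

The map $\lambda\mapsto\rho(\lambda)K$ is injective on $\Omega$.
Indeed, if $\lambda$ and $\mu$ have the same image, then $\rho(\lambda^{-1}\mu)$ fixes $K$ pointwise, so $\rho_0(\lambda^{-1}\mu)$ fixes the infinite set $\phi(K)$ pointwise and $\lambda=\mu$.
If $\lambda\in\Omega$ and $s\lambda\notin\Omega$, then $\rho(s)$ does not carry $\rho(\lambda)K$, so for each $s\in\Lambda$ there are only finitely many such $\lambda$.
This means that $\Omega$ has finite boundary in a Cayley graph of $\Lambda$.
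Since $\Lambda$ has one end, the complement of $\Omega$ is finite.

On the other hand, $\phi(K)\setminus\phi(\partial K)$ contains an open arc, and the repelling points of elements of $\rho_0(\Lambda)$ are dense.
So there are $1\neq\delta\in\Lambda$ and a non-empty open arc $O\subseteq\phi(K)\setminus\phi(\partial K)$ with $O\subseteq\rho_0(\delta)O$.
The fibers of $\phi$ are connected, so $\phi^{-1}(O)\subseteq K$, and therefore $\phi^{-1}(O)\subseteq\rho(\delta^i)K$ for all $i\geq0$.
Only finitely many standard arcs contain the non-empty open set $\phi^{-1}(O)$.
By injectivity, only finitely many positive powers of $\delta$ lie in $\Omega$, which is a contradiction.
\end{proof}

\begin{proposition}\label{PROP involution}
No element of order $2$ is a commutator in $T$.
\end{proposition}

\begin{proof}
Let $\Delta=\langle\alpha,\beta\mid[\alpha,\beta]^2\rangle$, and consider any orientation-preserving action of $\Delta$ on $S^1$ in which $[\alpha,\beta]$ has order $2$.
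The square of the commutator of lifts of $\alpha$ and $\beta$ is the translation by an integer $k$.
This integer is odd, because an orientation-preserving involution has no fixed points.
As $k/2\in[-1,1]$, we have $k=\pm1$.
The central extension defined by the action is
\[ \langle\alpha,\beta,\zeta\mid\zeta\text{ is central},\ [\alpha,\beta]^2=\zeta^k\rangle, \]
where $\zeta$ is the unit translation.
So the Euler classes of any two such actions agree up to sign.

One such action is that of $\Delta$ as the cocompact Fuchsian group of a hyperbolic torus with one cone point of order $2$.
Its restriction to a torsion-free subgroup $\Lambda$ of finite index, which is a closed surface group, is maximal.
If a commutator in $T$ had order $2$, it would define another such action $\Delta\to T$.
Its restriction to $\Lambda$ would be maximal too, contradicting Lemma~\ref{LEM maximal}.
\end{proof}

We can now complete the proof of the Main Theorem.

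\begin{corollary}\label{COR T}
The elements of $T$ that are not commutators are exactly the involutions, and $T$ has commutator width two.
\end{corollary}

\begin{proof}
By Lemma~\ref{LEM interpolation} some $h\in T$ has a trapping arc.
Theorem~\ref{THM circle}, applied to $h$ and $h^{-1}$, shows that each $g$ with $g^2\neq1$ is a commutator, and so is the identity.
By Proposition~\ref{PROP involution} the involutions, such as $x\mapsto x+1/2$, are not.

Given an involution $g$, take a dyadic arc $K$ disjoint from $gK$ and $1\neq f\in F_c(K)$.
Then $f^2\neq1$, and $(gf)^2\neq1$ because it agrees with $f$ on $K$.
Hence $g=(gf)f^{-1}$ is a product of two commutators.
\end{proof}

\end{document}
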